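\documentclass{article}
\usepackage{mathtools,amssymb,amsthm,booktabs,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}{Assumption}
\newtheorem{rem}[proposition]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\mass}[1]{\lVert #1\rVert}
\DeclareMathOperator{\cp}{Cap}

\title{Convergence of critical scale-free percolation to\\
superprocesses with $\alpha$-stable branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

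\begin{document}
\maketitle

\begin{abstract}
We study scale-free percolation on $\Z^d$. Vertices carry independent
Pareto weights, and $x$ and $y$ are joined with probability
$1-\exp(-\lambda W_xW_y|x-y|^{-d-\sigma})$. For $\sigma<\min(2,d/3)$
and an explicit range of Pareto indices, we prove that a large critical
cluster converges, after rescaling, to the total occupation measure of
a superprocess with $\sigma$-stable motion and $\alpha$-stable
branching. No spread-out assumption is needed. The index $\alpha$ lies
in $(1,2)$ when the Pareto index is below an explicit threshold, and
equals $2$ above it.

The proof adapts a principle of Foutel-Rodier, Schertzer and Tourniaire
for branching diffusions: the branching mechanism is set by the tail of
the reproductive value. In percolation this value depends in turn on
the branching mechanism, through a nonlinear equation. A cutoff and a
dilation argument turn this feedback into a contraction, which
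identifies the limit.
\end{abstract}

\section{Introduction}

\subsection{Context}

\paragraph{Critical clusters at large scales.}
Above the upper critical dimension, a large critical percolation
cluster should resemble a critical branching random walk. Its scaling
limit should then be the occupation measure of a superprocess with
quadratic branching, as in the work of Hara and Slade \cite{HS}.
Hutchcroft proved this without perturbative assumptions for long-range
percolation, where $x$ and $y$ are joined independently with
probability $1-\exp(-\lambda|x-y|^{-d-\sigma})$.

\begin{proposition}[\cite{Hut}]\label{prop:Hut}
Let $K$ be the cluster of the origin in critical long-range percolation
with $d>3\sigma$. Then $\P(|K|\ge n)\sim Cn^{-1/2}$ for some $C>0$.
Large clusters rescale to an integrated superprocess with quadratic
branching, whose motion is $\sigma$-stable if $\sigma<2$.
\end{proposition}

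Branching processes have further universality classes, with mechanisms
$Cz^\alpha$ for $\alpha\in(1,2)$. Percolation reaches these classes on
random graphs without geometry, when the degrees have infinite third
moment \cite{CbAH,BHL,CG}. It is natural to ask whether a percolation
model on a lattice can have such a scaling limit. The standard
candidate is the scale-free percolation of Deijfen, van der Hofstad and
Hooghiemstra \cite{DHH}, who established the phase transition and left
the behaviour at the critical point open.

\paragraph{Heavy tails and reproductive values.}
Foutel-Rodier, Schertzer and Tourniaire \cite{FST} proposed a criterion
for stable limits of spatial branching processes. What should matter is
the \emph{reproductive value} $h$ of an individual, that is, its mean
contribution to the distant future. If $h$ has a tail of index $\alpha$
in a typical large population, then the limit should be
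$\alpha$-stable. They confirmed this for a branching Brownian motion.
Their method is to remove individuals with large $h$, to compute the
moments of what remains, and to identify the limit from its behaviour
under dilation of the cutoff.

This article uses the same principle to find the scaling limit of
critical scale-free percolation. Two new difficulties appear. A cluster
is not a branching process. Moreover, $h$ is not an eigenfunction of a
known operator, because the clusters attached to a vertex of large
weight overlap heavily.

\subsection{Scale-free percolation}

Fix $d\ge1$, $0<\sigma<d$ and $q>2$. Let $(W_x)_{x\in\Z^d}$ be
independent copies of a variable $W$ with $\P(W>w)=w^{-q}$ for $w\ge1$.
Let $J(x)=|x|^{-d-\sigma}$ for $x\ne0$, where $|\cdot|$ is the
Euclidean norm, and let $J(0)=0$. Given the weights, each pair
$\{x,y\}$ is an edge independently with probability
\[
  1-\exp\big(-\lambda J(x-y)W_xW_y\big).
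\]
The critical value $\lambda_c$ for the existence of an infinite cluster
lies in $(0,\infty)$, and the degrees have tail index $q(d+\sigma)/d$
\cite{DHH}. We write $K$ for the cluster of the origin, $\P$ for the
joint law of weights and edges, and $\P_v=\P(\,\cdot\mid W_0=v)$.

Put $D=d/\sigma$ and
\[
  \theta_0=\frac{d-(\sigma\wedge1)}{d+\sigma-(\sigma\wedge1)},\qquad
  q_0=\frac{2d\,\theta_0}{d-\sigma}\ge 2,\qquad
  q_1=\frac{3(D-2)}{D-1}.
\]

\begin{hyp}\label{hyp}
We have $\sigma<2$, $D>3$, $q>q_0$ and $q\ne q_1$.
\end{hyp}

If $\sigma\le1$ then $q_0=2$, so that the condition $q>q_0$ only asks
for weights with finite variance. For $q<q_1$, let $\gamma$ be the
solution in $(0,D-1)$ of
\begin{equation}\label{eq:gamma}
  (q-2)\,\gamma\,(D-\gamma)=D-1-3\gamma .
\end{equation}
It is unique and satisfies $1<\gamma<(D-1)/3$, see
Section~\ref{sec:iteration}. For $q>q_1$, let $\gamma=1$. In both cases
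set
\[
  \alpha=1+\frac1\gamma,\qquad \theta=1-\frac1{D-\gamma}.
\]
Equation \eqref{eq:gamma} is equivalent to $q=(\alpha+1)\theta$.

\section{Main results and heuristics}

This section has three parts.
\begin{enumerate}
\item Section~\ref{sec:limit} defines the reproductive value and the
limiting object.
\item Section~\ref{sec:results} states the results, and
Section~\ref{sec:literature} compares them with earlier work.
\item Section~\ref{sec:heuristics} explains \eqref{eq:gamma} and
outlines the proof.
\end{enumerate}

\subsection{Reproductive value and limiting superprocess}
\label{sec:limit}

Take $\lambda=\lambda_c$. Let $K_r$ be the cluster of the origin when
edges longer than $r$ are deleted, and let $\mass{S}=\sum_{x\in S}W_x$.
The reproductive value of a vertex of weight $v$ is
\begin{equation}\label{eq:h}
  h(v)=\lim_{r\to\infty}\frac{\E_v\mass{K_r}}{\E[W_0\mass{K_r}]},
  \qquad\text{and we set}\quad \bar h=\E[h(W)].
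\end{equation}
Section~\ref{sec:cutoff} shows that the limit exists and lies in
$(0,v]$.

For $b\in(0,\infty]$ and smooth bounded $\zeta$, define
\[
  \Lc_b\zeta(x)=\lambda_c\ \mathrm{p.v.}\!\int
  \frac{\zeta(x+y)\indic_{|y|\le b}-\zeta(x)}{|y|^{d+\sigma}}\,\diff y,
  \qquad
  \mu_b=\lambda_c\int_{|y|>b}\frac{\diff y}{|y|^{d+\sigma}} .
\]
Thus $\Lc_\infty$ generates an isotropic $\sigma$-stable process, and
$\Lc_b$ generates this process killed at its first jump longer than
$b$. Let $\mathcal B$ be the set of bounded, uniformly continuous,
non-negative functions on $\R^d$.

Consider the superprocess $(X_t)$ with motion $\Lc_\infty$ and
branching mechanism $C_*z^\alpha$. Let $\NN_x$ be its canonical measure
and $Z=\int_0^\infty X_t\,\diff t$ its total occupation measure. For
$f\in\mathcal B$, the function $U_f(x)=\NN_x[1-e^{-Z(f)}]$ belongs to
$\mathcal B$ and solves
\begin{equation}\label{eq:super}
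  -\Lc_\infty U+C_*U^\alpha=f
\end{equation}
in the sense of distributions. This is the large-time limit of the
log-Laplace equation for occupation times \cite{Iscoe}. Constant
functions $f$ give
\begin{equation}\label{eq:Nmass}
  \NN_0\big(Z(1)\ge y\big)=\frac{(C_*y)^{-1/\alpha}}{\Gamma(1-1/\alpha)} .
\end{equation}

\subsection{Convergence of the critical cluster}\label{sec:results}

For $N\ge1$, define the rescaled cluster
\[
  Z_N=\frac1{\bar hN^{1+\gamma}}\sum_{x\in K}\delta_{x/N^{1/\sigma}} .
\]

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{hyp} holds and that $\lambda=\lambda_c$.
There is $C_*\in(0,\infty)$ such that the following holds for every
$v\ge1$.
\begin{enumerate}[(1)]
\item As $n\to\infty$,
\[
  \P_v(|K|\ge n)\sim\frac{h(v)}{\Gamma(1-1/\alpha)}
  \Big(\frac{\bar h}{C_*n}\Big)^{1/\alpha}.
\]
\item As $N\to\infty$, the law of $Z_N$ under
$\P_v(\,\cdot\mid Z_N(1)\ge1)$ converges to the law of $Z$ under
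$\NN_0(\,\cdot\mid Z(1)\ge1)$, for the weak topology on finite
measures.
\end{enumerate}
Both statements also hold under $\P$, with $\bar h$ in place of $h(v)$.
\end{theorem}

The second result expresses $C_*$ through the tail of the reproductive
value.

\begin{theorem}\label{thm:h}
Suppose in addition that $q<q_1$. Then $h(v)\sim A_*v^\theta$ as
$v\to\infty$, and $A_*$ and $C_*$ are determined by
\[
  C_*=(\alpha+1)\Gamma(-\alpha)A_*^{\alpha+1},\qquad
  A_*=\Lambda\,C_*^{-\gamma/(D-\gamma)}.
\]
The constant $\Lambda\in(0,\infty)$ is defined in \eqref{eq:Lambda} by
an equation on $\R^d$. It depends on the lattice model only through
$d,\sigma,q$ and $\lambda_c$.
\end{theorem}

Under the law $h(v)\P(W\in\diff v)/\bar h$, the function $h$ therefore
has a tail asymptotic to $cz^{-\alpha}$. This is the power-law tail
condition of \cite{FST}.

\begin{rem}
For $d=2$, $\sigma=1/5$ and $q=35/16$ we obtain $\alpha=3/2$. A random
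graph with the same degree exponent has $\alpha=45/32$. We do not treat
the boundary case $q=q_1$, the range $\sigma\ge2$, or the graph
distance inside the cluster.
\end{rem}

\subsection{Related literature}\label{sec:literature}

Deprez, Hazra and W\"uthrich \cite{DHW} proved that there is no
infinite cluster at $\lambda_c$ when $\sigma<d$. For marked random
connection models, Dickson and Heydenreich \cite{DH} verified a
triangle condition by lace expansion, and Caicedo and Dickson \cite{CD}
derived critical exponents from it. Those results concern the class
$\alpha=2$. Sharpness for some weighted models is proved in \cite{CK}.
In physics, scale-free networks embedded in a high enough dimension are
expected to behave as their non-spatial counterparts \cite{Wu},
although short cycles change the exponents in a solvable non-spatial
model \cite{Cir}. To our knowledge, no scaling limit was known for
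critical clusters of scale-free percolation, nor any percolation model
on $\Z^d$ whose limit has infinite-variance branching.

The closest result is Proposition~\ref{prop:Hut}, which is the case
$W\equiv1$. The use of an edge-length cutoff as the running parameter
is Hutchcroft's idea. Section~\ref{sec:cutoff} adapts his analysis of
the first moment and of spatial moments to random weights. We also use
the tree-graph argument of \cite{AN} and the ghost-field argument of
\cite{AB}.

From \cite{FST} we take the role of $h$, the removal of vertices with
large $h$ (Lemma~\ref{lem:lower}), and the identification of the limit
by dilating a cutoff (Section~\ref{sec:proof}). Their theorems do not
apply to percolation, and we work with Laplace transforms where they
use moments of all orders.

\subsection{Heuristics}\label{sec:heuristics}

Nothing in this subsection is used in the proofs. Mark a sparse set of
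vertices with intensity $f$, and let $u(x)$ be the chance that $x$ is
connected to a mark. We expect $-\Lc_\infty u+\psi(u)=f$ for some
effective mechanism $\psi$.

\paragraph{From $h$ to $\psi$.}
A vertex of weight $v$ starts a roughly Poisson number of branches that
reach a mark, with mean $h(v)u$. Hence
$\psi(u)\approx\E[h(W)(e^{-uh(W)}-1+uh(W))]$. If $h(v)=Av^\theta$, this
is a multiple of $A^{\alpha+1}u^\alpha$, with $\alpha+1=q/\theta$.

\paragraph{From $\psi$ to $h$.}
A vertex of weight $v$ acts on the rest of the graph as the source
$f=\lambda_cvJ$. If $\psi(u)=cu^\alpha$, the nonlinear term absorbs
this source up to the distance $R$ given by
$R^{d-\sigma\gamma}=c^\gamma v$. Only longer edges contribute fully, so
$h(v)\approx vR^{-\sigma}=c^{-\gamma/(D-\gamma)}v^{1-1/(D-\gamma)}$.

\medskip
Matching the exponents gives \eqref{eq:gamma}. On the constants, the two
steps act as $c\mapsto\mathrm{const}\cdot c^{-(2\gamma+1)/(D-\gamma)}$.
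By \eqref{eq:gamma}, this map contracts $\log c$ exactly when $q>2$.
Section~\ref{sec:apriori} runs this loop up to constants, which gives
compactness. Section~\ref{sec:equation} derives the equation for $u$
along subsequences. Section~\ref{sec:proof} runs the loop with exact
constants and shows that all subsequential limits agree.

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
Notation & Definition & Description\\
\midrule
$\tau,\chi,H$ & \eqref{eq:defs} & Two-point function and mean masses\\
$M,\Phi$ & \eqref{eq:defM} & Laplace transform of the mass, and its nonlinear part\\
$\P^*,\cp$ & \eqref{eq:cap} & Size-biased law, and capacity of a source\\
$j_r,t_r$ & Section~\ref{sec:cutoff} & Kernel of short edges, and intensity of long edges\\
$\psi=M^{-1}$ & Section~\ref{sec:equation} & Effective branching mechanism\\
\bottomrule
\end{tabular}
\caption{Main notation.}
\end{table}

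\section{Cluster inequalities}\label{sec:ineq}

This section compares clusters with branching processes. It only
requires i.i.d.\ weights with $W\ge1$ and $\E W^2<\infty$.

\subsection{Notation and standard tools}

A \emph{kernel} is a symmetric function $j$ with $0\le j\le\lambda J$
for some $\lambda$. It defines a graph with edge probabilities
$1-e^{-j(x-y)W_xW_y}$ and clusters $K_j(x)$. We write $K_j=K_j(0)$.
Given the weights, the graph of $j+k$ is the union of independent
graphs for $j$ and $k$.

For $f\ge0$ on $\Z^d$, let $|f|_1$ and $|f|_\infty$ be the usual norms.
For $\iota\in\{0,1\}$, put
$\ang{S,f}_\iota=\sum_{y\in S}W_y^\iota f(y)$ and
$\ang{S,f}=\ang{S,f}_1$. Let $\varphi(a)=e^{-a}-1+a$ and
$\ell(a)=(1-e^{-a})/a$. Define
\begin{gather}
  \tau_j(x)=\E[W_0W_x;x\in K_j],\qquad
  \chi_j=|\tau_j|_1=\E[W_0\mass{K_j}],\qquad
  H_j(v)=\E_v\mass{K_j},\label{eq:defs}\\
  M_j(s)=\E[W_0(1-e^{-s\mass{K_j}})],\qquad
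  \Phi_j(s)=\E[W_0\,\varphi(s\mass{K_j})]=s\chi_j-M_j(s).\label{eq:defM}
\end{gather}
The function $M_j$ is concave, $\Phi_j(s)/s$ increases, and
$\Phi_j(s)/s^2$ decreases.

If $\chi_j<\infty$, let $\P_j^*$ be the law biased by
$W_0\mass{K_j}/\chi_j$. For summable $f$, set
\begin{equation}\label{eq:cap}
  \cp_j(f)=\frac1{\chi_j}\sum_x\E\big[W_x(1-e^{-\ang{K_j(x),f}})\big]
  =\sum_yf(y)\,\E_j^*\big[\ell(\ang{K_j,f(y+\cdot)})\big].
\end{equation}
Both expressions equal $\chi_j^{-1}\E\sum_S\mass S(1-e^{-\ang{S,f}})$,
where $S$ runs over all clusters. Hence $\cp_j$ is increasing, concave
and subadditive. It is bounded by $|f|_1$, and also by the cardinality
of the support of $f$.

Summing instead over the clusters of the graph without the origin, we
have $H_j(v)=v+\E\sum_S\mass S(1-e^{-v\ang{S,j}})$. So $H_j$ is concave
and increasing, $H_j(v)\le vH_j(1)\le v\chi_j$, and
\begin{equation}\label{eq:Hcap}
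  H_j(v)-v\le\chi_j\cp_j(vj)\le\E[H_j(v+W)]\le H_j(v+\E W).
\end{equation}
For the middle inequality, raise $W_0$ by $v$. This adds independent
edges from the origin with intensities $vj(y)W_y$.

Besides the Harris inequality, we use the following two facts.

\paragraph{Disjoint paths.}
Condition on $W_z$. Paths from $z$ that share no other vertex are
witnessed by disjoint sets of independent vertex and edge variables.
The BK inequality, in its form for general product spaces \cite{AGH},
bounds the probability of disjoint occurrence by the product of the
probabilities. Weights at the endpoints are included by writing
$W_x=\int_0^\infty\indic_{W_x>a}\,\diff a$.

\paragraph{Domination.}
Condition on a finite $j$-cluster $A$. This always includes its weights
and its internal $j$-edges. The conditioning multiplies the law of each
outside weight by a decreasing function. The outside weights thus
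remain independent and become stochastically smaller. Given these
weights, the edges outside $A$ and the $k$-edges leaving $A$ keep their
law. This remains true for independent weights with different laws.

\subsection{The branching approximation}

\begin{lemma}\label{lem:branch}
Let $j,k$ be kernels with $\chi_j<\infty$, and let $f\ge0$ be bounded.
Fix $x$ and $\iota$. Put $A=K_j(x)$, $K=K_{j+k}(x)$,
\[
  u(y)=\E\big[W_y(1-e^{-\ang{K_{j+k}(y),f}_\iota})\big],\qquad
  \Theta_x=\ang{A,f}_\iota+\ang{A,k*u}.
\]
\begin{enumerate}[(i)]
\item $\E[\ang{K\setminus A,f}\mid A]\le\ang{A,k*\tau_{j+k}*f}$.
\item $\E[1-e^{-\ang{K,f}_\iota}\mid A]\le1-e^{-\Theta_x}$.
\item If $\chi_{j+k}<\infty$, then
\[
  0\le\E[W_x(1-e^{-\Theta_x})]-u(x)
  \le|f|_\infty\big(\chi_j+\chi_j|k|_1\chi_{j+k}-\chi_{j+k}\big).
\]
\end{enumerate}
\end{lemma}

Point (iii) says that the approximation is accurate for Laplace
functionals whenever it is accurate for the mean.

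\begin{proof}
Write $\E_A=\E[\,\cdot\mid A]$ and $g(y)=\sum_{a\in A}W_ak(y-a)$. For
$y\notin A$, let $S_y$ be its $(j+k)$-cluster in $\Z^d\setminus A$. The
set $K\setminus A$ is the union of those clusters $S$ that have a
$k$-edge to $A$, which happens with probability $1-e^{-\ang{S,g}}$.
Domination gives (i). With $\ell_y=\ell(\ang{S_y,g})$, we also get
\begin{equation}\label{eq:b1}
  \E_A\mass{K\setminus A}=\sum_{y\notin A}g(y)\,\E_A[W_y\ell_y\mass{S_y}].
\end{equation}

Mark each $y$ with probability $1-e^{-W_y^\iota f(y)}$, and call a
cluster marked if it contains a mark. Put
\[
  Y=\sum_{y\notin A}g(y)W_y\indic_{\{S_y\text{ marked}\}},\qquad
  \pi(t)=\E_Ae^{-tY}.
\]
Then $\E_Ae^{-\ang{K\setminus A,f}_\iota}=\pi(1)$. By domination,
$\E_AY\le\sum_yg(y)u(y)=\ang{A,k*u}$. Jensen's inequality gives (ii)
and the lower bound in (iii).

For the upper bound we argue as in the proof of Janson's inequality
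\cite{Janson}. Given $S_y$, the contribution of the other clusters to
$Y$ is stochastically smaller than $Y$. Therefore
\[
  -\pi'(t)=\E_A[Ye^{-tY}]\ge\pi(t)\sum_{y\notin A}g(y)\,
  \E_A\big[W_ye^{-t\ang{S_y,g}};S_y\text{ marked}\big].
\]
Integrating gives $\pi(1)\le e^{-Q}$, where
$Q=\sum_{y\notin A}g(y)\E_A[W_y\ell_y(1-e^{-\ang{S_y,f}_\iota})]$.

The quantity $|f|_\infty\mass S-1+e^{-\ang{S,f}_\iota}$ is non-negative
and increases with $S$ and its weights. By \eqref{eq:b1}, domination
and $\ell_y\le1$,
\[
  |f|_\infty\E_A\mass{K\setminus A}-Q
  \le\sum_yg(y)\big(|f|_\infty\chi_{j+k}-u(y)\big).
\]
It follows that
\[
  \pi(1)-e^{-\ang{A,k*u}}\le\ang{A,k*u}-Q
  \le|f|_\infty\big(\mass A\,|k|_1\chi_{j+k}-\E_A\mass{K\setminus A}\big).
\]
Multiply by $W_xe^{-\ang{A,f}_\iota}\le W_x$ and take expectations.
\end{proof}

In particular,
\begin{equation}\label{eq:three}
  \tau_{j+k}\le\tau_j+\tau_j*k*\tau_{j+k},\qquad
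  M_{j+k}(s)\le M_j\big(s+|k|_1M_{j+k}(s)\big),\qquad
  \frac1{\chi_j}\le\frac1{\chi_{j+k}}+|k|_1 .
\end{equation}
The last bound follows from the second by using $M_j(s)\le s\chi_j$ and
letting $s\to0$. It shows that $1/\chi_j$ is a Lipschitz function of
$j\in\ell^1$.

\subsection{The contribution of hubs}

The next two lemmas bound $\Phi_j$ from both sides in terms of mean
masses. Write $\Upsilon_s(y)=y\,\varphi(sy)$. This function is convex
and increasing and vanishes at $0$, so it is superadditive.

\begin{lemma}\label{lem:upper}
If $\chi_j<\infty$, then $\Phi_j(s)\le\E[\Upsilon_s(H_j(W))]$ and
\[
  \chi_j\,\P_j^*(\mass{K_j}>n)\le2\,\E\big[H_j(W)^2\min(1,H_j(W)/n)\big].
\]
\end{lemma}

\begin{proof}
Mark each $y$ with probability $1-e^{-sW_y}$. Suppose that $K_j$
contains $x$ and a mark. Then some vertex $z$ is joined to $0$, to $x$
and to a mark by three paths, possibly trivial, that meet only at $z$.
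Given $W_z=v$, the third path exists with probability at most
$1-e^{-sH_j(v)}$, by Jensen's inequality. Applying the BK inequality
and summing over $x$ and $z$ gives
\[
  \E\big[W_0\mass{K_j}(1-e^{-s\mass{K_j}})\big]
  \le\E\big[H_j(W)^2(1-e^{-sH_j(W)})\big].
\]
Integrate in $s$ for the first claim, and take $s=1/n$ for the second.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\chi_j<\infty$, $w>1$ and $n>0$. Let $(g_v)_{v>w}$ be a measurable
family with $0\le g_v\le(v-w)j$. Put $G=\E[|g_W|_1;W>w]$ and
\[
  \delta=\P_j^*(\mass{K_j}>n)+\frac{n^2\,\P(W>w)}{\chi_j}+nG .
\]
Then
\[
  \Phi_j(s)\ge\E\Big[\Upsilon_s\Big(\chi_j\big(\cp_j(g_W)-\delta|g_W|_1\big)_+\Big);W>w\Big].
\]
\end{lemma}

\begin{proof}
Call $z$ a hub if $W_z>w$. At each hub, let $W'_z$ be an independent
copy of $W$ conditioned on $W\le w$. Elsewhere let $W'_z=W_z$. The
weights $W'$ define a subgraph $\mathcal G'$. This weighted graph is
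independent of the positions and weights of the hubs.

Let each hub $z$ send a Poisson number of links to each $y$, with mean
$g_{W_z}(y-z)W'_y$. These links can be realised as further edges of the
original graph, because
\[
  W_zW_y-W'_zW'_y\ge(W_z-W'_z)W'_y+(W_y-W'_y)W'_z .
\]
Let $X_z$ be the total $W'$-mass of the $\mathcal G'$-clusters that
receive a link from $z$ and from no other hub. Then
$\sum_{z\in K_j}X_z\le\mass{K_j}$. Superadditivity and translation
invariance give
\begin{equation}\label{eq:l1}
  \Phi_j(s)=\E\Big[\frac{W_0}{\mass{K_j}}\Upsilon_s(\mass{K_j})\Big]
  \ge\sum_z\E\Big[\frac{W_0}{\mass{K_j}}\Upsilon_s(X_z);z\in K_j\Big]
  =\E[\Upsilon_s(X_0)].
\end{equation}

We use primes for masses computed with $W'$. Given $\mathcal G'$, a
cluster $S$ receives on average at most $G\mass S'$ links from hubs
other than $0$. Thus, for $v>w$,
\[
  \E_vX_0\ge\E\sum_S\mass S'\,(1-e^{-\ang{S,g_v}'})\,(1-G\mass S')_+ .
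\]
A cluster of the original graph that has no hub is also a cluster of
$\mathcal G'$, with the same weights. Keep only such clusters with mass
at most $n$. As in \eqref{eq:cap}, this gives
\[
  \E_vX_0\ge\chi_j\Big(\cp_j(g_v)-|g_v|_1\big[nG+
  \P_j^*(\mass{K_j}>n\text{ or $K_j$ has a hub})\big]\Big).
\]
By translation invariance,
\[
  \E[W_0\mass{K_j};\mass{K_j}\le n,\text{ $K_j$ has a hub}]
  \le n\,\E[\mass{K_j};\mass{K_j}\le n,\ W_0>w]\le n^2\,\P(W>w).
\]
So the square bracket is at most $\delta$. Jensen's inequality in
\eqref{eq:l1}, conditionally on $W_0$, ends the proof.
\end{proof}

\section{Percolation with a length cutoff}\label{sec:cutoff}

Assumption~\ref{hyp} holds from now on. Let
$j_r=\lambda J\indic_{|x|\le r}$ and
$t_r=|\lambda J-j_r|_1\sim\mathrm{const}\cdot r^{-\sigma}$. A subscript
$r$ refers to the kernel $j_r$, and no subscript refers to $\lambda J$.
By Assumption~\ref{hyp} we can fix $p$ with
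\[
  \frac{2d}{d-\sigma}<p<\min\Big(3,\frac q{\theta_0}\Big),
  \qquad\text{and we let}\quad
  \eps=\min\Big(\sigma,\frac{d(p-2)}p-\sigma\Big)>0 .
\]
This section proves the following result.

\begin{proposition}\label{prop:cutoff}
Let $\lambda=\lambda_c$. There are $r_0,c,C>0$ such that, for
$r\ge r_0$ and $s\le1$,
\begin{gather}
  1\le t_r\chi_r\le1+Cr^{-\eps}\le2,\label{eq:chi}\\
  \sum_xe^{c|x|/r}\tau_r(x)\le C\chi_r,\label{eq:local}\\
  M(s)\ge cs^{1/(p-1)}.\label{eq:Mlow}
\end{gather}
\end{proposition}

\subsection{The mean mass}

In the next two lemmas, $W$ may have any law with $W\ge1$ and
$\P(W>w)\le w^{-q}$. The constants do not depend on this law and are
locally uniform in $\lambda>0$.

\begin{lemma}\label{lem:crude}
If $j\le\lambda J$ and $\chi_j<\infty$, then
$\E[W_0\mass{K_j};\mass{K_j}>n]\le C+C\chi_j^pn^{2-p}$. If
$\chi_{\lambda J}=\infty$, then \eqref{eq:Mlow} holds at $\lambda$.
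\end{lemma}

\begin{proof}
A path from $0$ to a vertex outside the ball of radius $L\ge1$ has a
last exit from this ball. The sum of $J$ over the edges leaving the
ball is at most $CL^{d-(\sigma\wedge1)}\log(2L)$. Hence
\[
  H_j(v)\le v+CL^d+C\chi_j\big(vL^{-\sigma}+L^{d-(\sigma\wedge1)}\log(2L)\big).
\]
Choosing $L^{d+\sigma-(\sigma\wedge1)}=v$ gives
$H_j(v)\le Cv+C\chi_jv^{\theta_0}\log(2v)$. The first claim now follows
from Lemma~\ref{lem:upper}, since $2<p<3$ and $p\theta_0<q$.

Suppose that $\chi_{\lambda J}=\infty$. By \eqref{eq:three}, every
large number $\chi$ is the mean mass at some smaller parameter. With
$n=C'\chi^{(p-1)/(p-2)}$ and $C'$ large, the first claim gives
$M(1/n)\ge c\chi/n$. This is \eqref{eq:Mlow}.
\end{proof}

\begin{lemma}\label{lem:mean}
There are $r_0$ and $C$ such that, if $\chi_{\lambda J}<\infty$, then
$1/\chi_r\ge t_r-Cr^{-\sigma-\eps}$ for all $r\ge r_0$.
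\end{lemma}

\begin{proof}
Let $k=j_{2r}-j_r$, and let the $k$-edges appear at constant rates over
times $a\in[0,1]$. Write $\chi=\chi_{j_r+ak}$. The compensation formula
and translation invariance give
\[
  \frac{\diff\chi}{\diff a}
  =\sum_yk(y)\,\E\big[W_0W_y\mass{K(0)}\mass{K(y)};0\not\conn y\big].
\]
Replace both masses by their minimum with $n$. Then apply the Harris
inequality and subtract the contribution of $\{0\conn y\}$. We obtain
\[
  \frac{\diff\chi}{\diff a}\ge
  |k|_1\,\E[W_0(\mass K\wedge n)]^2-|k|_\infty n^2\chi .
\]
Take $n=\chi r^{d/p}$. By Lemma~\ref{lem:crude} and
$|k|_\infty\le C|k|_1r^{-d}$, the right-hand side is at least
$|k|_1\chi^2(1-C/\chi-C\chi r^{-\sigma-\eps})$. Therefore
\begin{equation}\label{eq:step}
  \frac1{\chi_r}-\frac1{\chi_{2r}}\ge(t_r-t_{2r})
  \Big(1-\frac C{\chi_r}-C\chi_{2r}r^{-\sigma-\eps}\Big).
\end{equation}

We prove $1/\chi_r\ge t_r-C_2r^{-\sigma-\eps}$ by downward induction
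from $2r$ to $r$. The bound holds for large $r$, because
$1/\chi_r\ge1/\chi_{\lambda J}>0$. Suppose that it holds at $2r$. If
$r\ge r_0(C_2)$, this gives $\chi_{2r}\le2/t_{2r}$. We may assume
$1/\chi_r\le t_r$. Then \eqref{eq:step} yields
\[
  1/\chi_r\ge t_r-C_2(2r)^{-\sigma-\eps}-C_1r^{-\sigma-\eps},
\]
where $C_1$ does not depend on $C_2$. The choice
$C_2=C_1/(1-2^{-\sigma-\eps})$ closes the induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cutoff}}

Let $\lambda_T=\sup\{\lambda:\chi_{\lambda J}<\infty\}\le\lambda_c$. By
\eqref{eq:three}, we have $\lambda_T>0$ and
$\chi_{\lambda_TJ}=\infty$, and so $t_r\chi_r\ge1$ at $\lambda_T$.
Lemma~\ref{lem:mean} extends to $\lambda_T$ by continuity. With
Lemma~\ref{lem:crude}, this proves \eqref{eq:chi} and \eqref{eq:Mlow}
at $\lambda_T$.

\medskip\noindent\emph{Step 1. The two critical points agree.}
For $\lambda>\lambda_T$ we have $t_r\chi_r\ge\lambda/\lambda_T$. The
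conclusion of Lemma~\ref{lem:mean} thus fails at some large $r$. By
monotone convergence, it also fails for the weights $W\wedge w$ if $w$
is large. This truncated model therefore has infinite mean mass, and it
satisfies \eqref{eq:Mlow}. By Lemma~\ref{lem:AB}, it percolates at
every larger parameter. Hence $\lambda_c=\lambda_T$.

\medskip\noindent\emph{Step 2. Spatial decay.}
For symmetric $f$, let $\hat f(\xi)=\sum_x\cosh(\xi x_1)f(x)$. This
transform turns convolutions into products. Put
$\delta_r=\hat\tau_r(\xi)/\chi_r-1$ and $k=j_{2r}-j_r$. For large $r$
we have $\chi_r|k|_1<1$, so iterating \eqref{eq:three} gives
\[
  \tau_{2r}\le F\coloneqq\sum_{m\ge0}(\tau_r*k)^{*m}*\tau_r,
  \qquad\text{and hence}\qquad
  \chi_{2r}\delta_{2r}\le\hat F(\xi)-\hat F(0).
\]
Here $1/\hat F=1/\hat\tau_r-\hat k$ whenever this is positive. By
\eqref{eq:chi}, $\hat F(0)\sim\chi_{2r}\sim2^\sigma/t_r$. For
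$\xi r\le1$, we also have
$1/\hat F(0)-1/\hat F(\xi)\le t_r(\delta_r+C\xi^2r^2)$. Fix
$\Delta\in(2^\sigma,4)$, which is possible since $\sigma<2$. We can
then find $r_1,\delta_*>0$ such that
\begin{equation}\label{eq:delta}
  \delta_{2r}\le\Delta(\delta_r+C\xi^2r^2)
  \qquad\text{whenever } r\ge r_1 \text{ and } \delta_r+C\xi^2r^2\le\delta_*.
\end{equation}

At the scale $r_1$, the BK inequality gives, for $|x|>L$,
\[
  \tau_{r_1}(x)\le\sum_{|a|\le L<|y|}\tau_{r_1}(a)\,j_{r_1}(y-a)\,\tau_{r_1}(x-y)
  \le\tfrac12\max_{|y|\le L+r_1}\tau_{r_1}(x-y).
\]
The second inequality holds for large $L$, because $\tau_{r_1}$ is
summable and $j_{r_1}$ has finite range. So $\tau_{r_1}$ decays
exponentially, and $\delta_{r_1}\le C_1\xi^2r_1^2$ for small $\xi$.

Enlarge $C_1$ so that $\Delta(C_1+C)\le4C_1$. By \eqref{eq:delta} and
induction, $\delta_r\le C_1\xi^2r^2$ for all $r=2^ir_1$ with
$\xi r\le c$. Lattice symmetry and monotonicity in $r$ give
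\eqref{eq:local}. \qed

\subsection{First consequences}

From now on $\lambda=\lambda_c$, and constants depend only on
$d,\sigma,q$ unless stated otherwise. Let $r_0\le\rho\le r<\infty$.
Since $1+(t_\rho-t_r)\chi_r\le t_\rho\chi_r$, Lemma~\ref{lem:branch}(i)
gives $\E[\mass{K_r}\mid K_\rho]\le t_\rho\chi_r\mass{K_\rho}$. For any
function $Y\ge0$ of $K_\rho$ and its weights and edges, it follows that
\begin{equation}\label{eq:bias}
  \E_r^*[Y]\le t_\rho\chi_\rho\,\E_\rho^*[Y].
\end{equation}
As $\ell$ decreases, this implies $\cp_r\le2\cp_\rho$. The error in
Lemma~\ref{lem:branch}(iii), for $j=j_\rho$ and $k=j_r-j_\rho$, is at
most
\begin{equation}\label{eq:error}
  |f|_\infty\chi_r(t_\rho\chi_\rho-1)\le C|f|_\infty\chi_r\rho^{-\eps}.
\end{equation}

We also get $H_r(v)/\chi_r\le t_\rho H_\rho(v)$. Letting $r\to\infty$
and then $\rho\to\infty$ shows that the limit \eqref{eq:h} exists. We
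have $h(v)\le vh(1)\le v$. Dominated convergence gives
\begin{equation}\label{eq:hnorm}
  \E[Wh(W)]=1,\qquad t_r\,\E[H_r(W)]\to\bar h .
\end{equation}
In particular $h(v)\ge h(1)>0$.

\section{A priori bounds}\label{sec:apriori}

The aim of this section is the following compactness estimate.

\begin{proposition}\label{prop:apriori}
We have $cs^{1/\alpha}\le M(s)\le Cs^{1/\alpha}$ for $s\le1$. If
$q>q_1$, then $s/M(s)^2$ converges as $s\to0$.
\end{proposition}

\subsection{Two preliminary estimates}

The first lemma recovers $M$ from a model with a short cutoff.

\begin{lemma}\label{lem:read}
Define $R$ by $R^\sigma=M(s)/s$. There are $\eps_1,L_0>0$ such that,
for $L_0\le L\le R^{\eps_1}$ and $\rho=R/L$,
\[
  t_\rho\Phi_\rho\big(t_\rho M(s)\big)=s\,(1+O(L^{-\sigma})).
\]
\end{lemma}

\begin{proof}
Let $r=LR$ and $z=M_r(s)$. By \eqref{eq:three} and concavity,
$z\le M(s)\le z(1+t_rR^\sigma)$. Hence
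\[
  s'\coloneqq s+(t_\rho-t_r)z=t_\rho M(s)(1+O(L^{-\sigma})).
\]
Lemma~\ref{lem:branch}(iii) and \eqref{eq:error} give
$M_\rho(s')=z+O(s\chi_r\rho^{-\eps})$. Therefore
\[
  t_\rho\Phi_\rho(s')=t_\rho\chi_\rho s'-t_\rho M_\rho(s')
  =s-t_rz+O(sL^{2\sigma}\rho^{-\eps})=s\,(1+O(L^{-\sigma})),
\]
provided that $\eps_1$ is small. Since $\Phi_\rho$ increases and
$\Phi_\rho(s)/s^2$ decreases, we may replace $s'$ by $t_\rho M(s)$.
\end{proof}

For $\beta\in[0,\gamma]$ and $\kappa\in(0,1]$, consider the property
\[
  \mathbf U(\beta,\kappa):\qquad
  M(s)\le s\,(\kappa s)^{-1/(1+\beta)}\quad\text{for all } s>0 .
\]
The second lemma shows that it limits the effect of the short edges of
a hub.

\begin{lemma}\label{lem:screen}
Suppose that $\mathbf U(\beta,\kappa)$ holds. For $v\ge1$, define $R$
by $R^{d-\sigma\beta}=\kappa v$. Then, for $r\ge r_0$ and $a\le1$,
\[
  \cp_r(vj_r\indic_{|x|\le aR})\le C+Ca^{\nu}vR^{-\sigma},
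  \qquad H_r(v)\le v+C\chi_r\,vR^{-\sigma}.
\]
The constants $C,\nu>0$ do not depend on $\beta$ or $\kappa$.
\end{lemma}

\begin{proof}
We use the subadditivity of $\cp_r$. The ball of radius $r_0$
contributes at most $C$. Cover the rest by shells $\rho<|x|\le2\rho$,
with $\rho=2^ir_0\le\min(aR,r)$.

Let $f$ be the restriction of $vj_r$ to one shell. Then
$|f|_\infty\le s\coloneqq\lambda_cv\rho^{-d-\sigma}$ and
$|f|_1\le Cv\rho^{-\sigma}$. Take $L\ge1$ and use the first formula in
\eqref{eq:cap} for $\cp_\rho(f)$. Bound the terms with
$|x|\le(L+2)\rho$ by $M(s)$, and the others by $\tau_\rho*f(x)$. By
\eqref{eq:local},
\[
  \cp_r(f)\le2\cp_\rho(f)\le CL^d\rho^{d-\sigma}M(s)+Cv\rho^{-\sigma}e^{-cL}.
\]
Property $\mathbf U(\beta,\kappa)$ gives
\[
  \rho^{d-\sigma}M(s)\le CvR^{-\sigma}(\rho/R)^{(d-\sigma-2\sigma\beta)/(1+\beta)}
  \le CvR^{-\sigma}(\rho/R)^{2\nu},
\]
where $2\nu=(d-\sigma-2\sigma\gamma)/(1+\gamma)>0$. The choice
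$L=(R/\rho)^{\nu/d}$ yields $\cp_r(f)\le CvR^{-\sigma}(\rho/R)^\nu$.
Summing over the shells proves the first bound.

For the second, use \eqref{eq:Hcap} and the first bound with $a=1$. The
edges longer than $R$ contribute at most $vt_R\le CvR^{-\sigma}$, and
$vR^{-\sigma}\ge1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori} for $q>q_1$}

Let $s_1\in[s/2,s]$. Apply Lemma~\ref{lem:read} to $s$ and to $s_1$,
with the same cutoff $\rho=R^{1-\eps_2}$. Here $R^\sigma=M(s)/s$ and
$\eps_2>0$ is small and fixed. By \eqref{eq:Mlow}, $R$ is at least a
positive power of $1/s$. Since $\Phi_\rho(a)/a^2$ decreases, we obtain
\[
  \frac{s_1}{M(s_1)^2}\ge(1-Cs^{c})\,\frac{s}{M(s)^2}
\]
for small $s$. These errors are summable along dyadic $s$. So
$s/M(s)^2$ has a limit in $(0,\infty]$, and $\mathbf U(1,\kappa)$ holds
for some $\kappa$.

Lemma~\ref{lem:screen} now gives
$t_\rho H_\rho(v)\le t_\rho v+Cv^\theta$. The condition $q>q_1$ means
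that $\E W^{3\theta}<\infty$. By Lemmas~\ref{lem:read}
and~\ref{lem:upper},
\[
  s\le Ct_\rho^2M(s)+CM(s)^2=o(s)+CM(s)^2 .
\]
The limit is therefore finite. \qed

\subsection{Proof of Proposition~\ref{prop:apriori} for $q<q_1$}
\label{sec:iteration}

For $\beta\in[0,D-1]$, define
\[
  T(\beta)=\frac{D-1-\beta}{(q-2)(D-\beta)+2},\qquad
  \omega(\beta)=\frac q{(q-2)(D-\beta)+2}.
\]
Then $T'=-\omega^2/q\in[-1/2,0)$ and $T(0)<(D-1)/2$. So $T$ is a
decreasing contraction of $[0,D-1]$, and its fixed-point equation is
\eqref{eq:gamma}. The condition $q<q_1$ reads $T(1)>1$, which gives
$\gamma>1$. The bound $\gamma<(D-1)/3$ follows from \eqref{eq:gamma}.
On $[0,T(0)]$ we have $\omega\le\omega_0\coloneqq q/(2q-2)<1$.

We will use the following identity twice. If $R^{d-\sigma\beta}=Bv$ and
$y=vR^{-\sigma}$, then
\begin{equation}\label{eq:identity}
  v^{-q}=B^{-\omega(\beta)/T(\beta)}\,y^{-2-1/T(\beta)} .
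\end{equation}

For $\beta'\in[\gamma,T(0)]$ and $B\ge1$, consider the property
\[
  \mathbf V(\beta',B):\qquad
  \P_r^*(\mass{K_r}>n)\le C_0r^{-\sigma}
  +\Big(\frac{Br^{\sigma(1+\beta')}}n\Big)^{1/\beta'}
  \quad\text{for all } r\ge r_0,\ n>0 .
\]
The constant $C_0$ is fixed by the next proof. In this subsection, no
constant depends on $\beta,\beta',\kappa$ or $B$.

\begin{lemma}\label{lem:UV}
$\mathbf U(\beta,\kappa)$ implies
$\mathbf V(T(\beta),C\kappa^{-\omega(\beta)})$.
\end{lemma}

\begin{proof}
Put $\beta'=T(\beta)\in[\gamma,T(0)]$. Let $y(v)=vR^{-\sigma}$, with
$R$ as in Lemma~\ref{lem:screen}. That lemma and Lemma~\ref{lem:upper}
give
\[
  \P_r^*(\mass{K_r}>n)\le C_0r^{-\sigma}
  +Cr^\sigma\,\E\big[y(W)^2\min(1,y(W)r^\sigma/n)\big].
\]
By \eqref{eq:identity},
$\P(y(W)>z)\le\kappa^{-\omega(\beta)/\beta'}z^{-2-1/\beta'}$ for all
$z>0$. The exponent $2+1/\beta'$ stays in a compact subset of $(2,3)$.
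The expectation is thus at most
$C\kappa^{-\omega(\beta)/\beta'}(n/r^\sigma)^{-1/\beta'}$, as required.
\end{proof}

For the converse, we first show that long edges bring back little mass
to a given region.

\begin{lemma}\label{lem:return}
Suppose that $\mathbf V(\beta',B)$ holds. For $r_0\le R\le r$ and
summable $f\ge0$,
\begin{align*}
  \E_r^*[1\wedge\ang{K_R,f}]&\le CR^{-\sigma}
  +C\big(BR^{\sigma(1+\beta')}|f|_\infty\big)^{1/(1+\beta')},\\
  \E_r^*[1\wedge\ang{K_r\setminus K_R,f}]&\le CR^{-\sigma}
  +C\big(BR^{\sigma(1+\beta')-d}|f|_1\big)^{1/(1+\beta')}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:bias}, the first expectation is at most
$2\P_R^*(\mass{K_R}>n)+2n|f|_\infty$. Optimise over $n$.

For the second, let $\rho'<\rho$ be consecutive terms of the sequence
$\min(2^iR,r)$. By \eqref{eq:three},
$\tau_\rho-\tau_{\rho'}\le\chi_\rho^2|j_\rho-j_{\rho'}|_\infty
\le C\rho^{\sigma-d}$. Using \eqref{eq:bias} again,
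\begin{align*}
  \E_r^*[1\wedge\ang{K_\rho\setminus K_{\rho'},f}]
  &\le2\P_\rho^*(\mass{K_\rho}>n)
  +\frac{2n}{\chi_\rho}\sum_xf(x)(\tau_\rho-\tau_{\rho'})(x)\\
  &\le2\P_\rho^*(\mass{K_\rho}>n)+Cn\rho^{-d}|f|_1 .
\end{align*}
Optimise over $n$ and sum over $\rho$. The terms decay geometrically,
since $\sigma(1+\beta')-d\le-(d-\sigma)/2$.
\end{proof}

\begin{lemma}\label{lem:VU}
$\mathbf V(\beta',B)$ implies
$\mathbf U(T(\beta'),cB^{-\omega(\beta')})$.
\end{lemma}

\begin{proof}
Let $\eta$ be a small constant and $R_0$ a large one. Take $R\ge R_0$
such that $w\coloneqq\eta R^{d-\sigma\beta'}/B\ge2$. Put
\[
  f=w(j_{2R}-j_R),\qquad y=wR^{-\sigma},\qquad s=w^{-q}y,\qquad
  r^\sigma=\frac1{sy}.
\]
Then $|f|_1$ is of order $y$, and $r=R^2w^{(q-2)/\sigma}\ge2R$. For $f$
and its translates, both bounds in Lemma~\ref{lem:return} are at most
$CR^{-\sigma}+C\eta^{1/(1+\beta')}$. Since $\ell(a)\ge1-(1\wedge a)$,
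\eqref{eq:cap} gives $\cp_r(f)\ge|f|_1/2$.

We claim that
\begin{equation}\label{eq:claim}
  \Phi_r(s)\ge cs\chi_r .
\end{equation}
Let $n=\eta'/s$, where $\eta'$ is another small constant. If
$\P_r^*(\mass{K_r}>n)\ge\eta'$, then
$\Phi_r(s)\ge\varphi(\eta')s\chi_r$. Otherwise apply
Lemma~\ref{lem:lower} with $g_v=f\indic_{v>2w}$. Here $G\le Cs$ and
$n^2w^{-q}/\chi_r\le C\eta'^2$, so $\delta\le C\eta'\le1/4$. We get
$\Phi_r(s)\ge(2w)^{-q}\Upsilon_s(\chi_r|f|_1/4)$. Since $sy\chi_r$ is
of order one, this proves \eqref{eq:claim}.

Now let $s'=s+t_rM(s)$. We use \eqref{eq:three}, then \eqref{eq:claim}
with the monotonicity of $\Phi_r(a)/a$, and then \eqref{eq:chi} with
$R_0$ large:
\[
  s'-s\le t_rM_r(s')\le(1-c)\,t_r\chi_rs'\le(1-c/2)s'.
\]
Hence $M(s)\le Cs/t_r\le C/y$. By \eqref{eq:identity},
\[
  \frac1y=s\big((B/\eta)^{-\omega(\beta')}s\big)^{-1/(1+T(\beta'))}.
\]
As $R$ varies, $s$ covers an interval $(0,s_0]$, so the claim holds
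there. The right-hand side of the last display increases with $s$. At
$s_0$ it is at least $1/\max(2,R_0^d)$. Since $M\le\E W$, the claim
also holds for $s>s_0$.
\end{proof}

We can now conclude. The bound $M\le\E W$ is $\mathbf U(0,1/\E W)$.
Lemmas~\ref{lem:UV} and~\ref{lem:VU} show that
\[
  \mathbf U(\beta,\kappa)\implies
  \mathbf U\big(T(T(\beta)),c\kappa^{\omega_0}\big).
\]
Under iteration $\beta$ increases to $\gamma$, while $\kappa$ stays
bounded away from $0$ because $\omega_0<1$. Passing to the limit, and
applying Lemma~\ref{lem:UV} once more, we find constants $\kappa,B$
such that
\begin{equation}\label{eq:UV}
  \mathbf U(\gamma,\kappa)\quad\text{and}\quad\mathbf V(\gamma,B)
  \quad\text{hold.}
\end{equation}
The first is the upper bound on $M$. The second gives
$M(s)\ge M_r(s)\ge cs\chi_r$ for $s=r^{-\sigma(1+\gamma)}$ and large
$r$, which is the lower bound. \qed

\section{The limiting equation}\label{sec:equation}

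By Proposition~\ref{prop:apriori}, $M$ has a convex inverse $\psi$ on
$[0,\E W)$, and
\[
  0<c_-\coloneqq\liminf_{z\to0}\frac{\psi(z)}{z^\alpha}
  \le c_+\coloneqq\limsup_{z\to0}\frac{\psi(z)}{z^\alpha}<\infty .
\]
So every sequence $N\to\infty$ has a subsequence along which
\begin{equation}\label{eq:subseq}
  N^{1+\gamma}\psi(zN^{-\gamma})\to\Psi(z),\qquad z\ge0 .
\end{equation}
The limit is convex and satisfies
$c_-z^\alpha\le\Psi(z)\le c_+z^\alpha$. In particular it is continuous
and strictly increasing.

Put $R=N^{1/\sigma}$. For $f\in\mathcal B$, let
$f_N(x)=N^{-1-\gamma}f(x/R)$ and
\[
  u_r(x)=\E\big[W_x(1-e^{-\ang{K_r(x),f_N}_\iota})\big],\qquad r\le\infty .
\]
Set $m_1=1$ and $m_0=\bar h$.

\begin{proposition}\label{prop:equation}
Let $b\in(0,\infty]$. Along any sequence satisfying \eqref{eq:subseq},
$N^\gamma u_{bR}(\lfloor Rx\rfloor)$ converges locally uniformly to the
unique solution $U\in\mathcal B$ of
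\begin{equation}\label{eq:limit}
  -\Lc_bU+\Psi(U)=m_\iota f .
\end{equation}
If $b<\infty$, $\iota=1$ and $f(x)\le C(1+|x|)^{-d-\sigma}$, then also
$N^{1+\gamma-D}\cp_{bR}(f_N)\to\mu_b\int U$.
\end{proposition}

\begin{proof}
\emph{Step 1. Compactness.}
For every $r\le\infty$,
\[
  u_r(x)\le M(|f_N|_\infty),\qquad
  |u_r(x)-u_r(x')|\le M\big(|f_N(x+\cdot)-f_N(x'+\cdot)|_\infty\big).
\]
By Proposition~\ref{prop:apriori}, the rescaled functions are uniformly
bounded and have a common modulus of continuity on $R^{-1}\Z^d$.
Uniqueness for \eqref{eq:limit} is proved in Lemma~\ref{lem:compare}.
It is thus enough to show that every subsequential limit $U$ is a
solution.

Put $r=bR$ if $b<\infty$, and $r=R\log R$ otherwise. In the second
case, Lemma~\ref{lem:branch}(ii) gives
\[
  0\le u_\infty-u_r\le M(t_r|u_\infty|_\infty)=o(N^{-\gamma}).
\]
So we may work with $u=u_r$ in both cases.

Let $\rho=R/\log R$ and $k=j_r-j_\rho$. We apply
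Lemma~\ref{lem:branch}(iii) with $A=K_\rho(x)$. Writing
$1-e^{-\Theta}=\Theta-\varphi(\Theta)$ and using \eqref{eq:error}, we
get, uniformly in $x$,
\begin{equation}\label{eq:discrete}
  (u-\tau_\rho*k*u)(x)+\E[W_x\varphi(\Theta_x)]
  =\E[W_x\ang{A,f_N}_\iota]+o\big(t_\rho^{-1}N^{-1-\gamma}\big).
\end{equation}
We multiply by $t_\rho N^{1+\gamma}$ and take the limit of each term.

\medskip\noindent\emph{Step 2. The source.}
The term on the right is the convolution of $f_N$ with a kernel bounded
by $\tau_\rho$. This kernel has mass $\chi_\rho$ if $\iota=1$. If
$\iota=0$, its mass is $\E[W_0|K_\rho|]=\E[H_\rho(W)]$, by translation
invariance. By \eqref{eq:chi}, \eqref{eq:local} and \eqref{eq:hnorm},
the rescaled term equals $m_\iota f(x/R)+o(1)$.

\medskip\noindent\emph{Step 3. The nonlinear term.}
Let $A'$ be the part of $A$ at distance more than $\rho\sqrt{\log R}$
from $x$. We have $|k|_1\sim t_\rho$, and all but $o(t_\rho)$ of this
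mass lies within distance $\rho\sqrt{\log R}=o(R)$ of the origin. Also
$|f_N|_\infty=o(t_\rho N^{-\gamma})$. Step~1 therefore gives
\[
  \big|\Theta_x-t_\rho u(x)\mass A\big|
  \le t_\rho N^{-\gamma}\big(o(1)\mass A+C\mass{A'}\big).
\]
The function $\varphi$ is increasing and $1$-Lipschitz. By
\eqref{eq:local}, the rescaled contribution of $A'$ is
$O((\log R)^\sigma e^{-c\sqrt{\log R}})=o(1)$. Up to this error, the
rescaled term lies between the two values
\[
  N^{1+\gamma}t_\rho\Phi_\rho\big(t_\rho(u(x)\pm o(N^{-\gamma}))_+\big).
\]
By Lemma~\ref{lem:read} and \eqref{eq:subseq},
$N^{1+\gamma}t_\rho\Phi_\rho(t_\rho zN^{-\gamma})\to\Psi(z)$. This is
locally uniform in $z\ge0$ by monotonicity. So the rescaled term equals
$\Psi(N^\gamma u(x))+o(1)$.

\medskip\noindent\emph{Step 4. The linear term.}
Sum \eqref{eq:discrete} against $R^{-d}\zeta_R$, where
$\zeta_R=\zeta(\cdot/R)$ and $\zeta$ is smooth with compact support. By
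symmetry, the convolutions can be moved onto $\zeta_R$. Write
\[
  \tau_\rho*k*\zeta_R-\zeta_R
  =\tau_\rho*(k*\zeta_R-|k|_1\zeta_R)
  +(|k|_1\chi_\rho-1)\zeta_R
  +|k|_1(\tau_\rho*\zeta_R-\chi_\rho\zeta_R).
\]
Multiply by $Nt_\rho$ and rescale space by $R$. The three terms then
converge in $L^1(\R^d)$, as follows.
\begin{itemize}
\item The first tends to $\Lc_b\zeta+\mu_b\zeta$. Indeed,
$N(k*\zeta_R-|k|_1\zeta_R)$ is a Riemann sum for this function, and
$t_\rho\tau_\rho$ is an approximate identity. Jumps shorter than $aR$
contribute $O(a^{2-\sigma})$, by symmetry and Taylor's formula.
\item The second tends to $-\mu_b\zeta$, because
$Nt_\rho(t_\rho\chi_\rho-1)\to0$ and $Nt_r\to\mu_b$.
\item The third is $O((\rho/R)^{2-\sigma})$, by symmetry, Taylor's
formula and \eqref{eq:local}.
\end{itemize}
Hence $U$ solves \eqref{eq:limit}.

For the last claim, recall that $\cp_r(f_N)=\chi_r^{-1}\sum_xu(x)$ and
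$\chi_r^{-1}\sim\mu_b/N$. The bound $u\le\tau_r*f_N$ and
\eqref{eq:local} show that no mass escapes to infinity.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:h}}
\label{sec:proof}

The proof has three steps.
\begin{enumerate}
\item[(A)] We bound the reproductive value in terms of $c_\pm$, by
dilating the cutoffs in the limiting equation.
\item[(B)] We bound $c_\pm$ in terms of the reproductive value and
deduce that $c_+=c_-$.
\item[(C)] We pass from Laplace functionals to the law of the cluster.
\end{enumerate}
For $q>q_1$, Proposition~\ref{prop:apriori} already gives $c_+=c_-$. We
therefore assume $q<q_1$ in Steps (A) and (B).

\subsection{Step (A)}

Let $g_a(x)=\lambda_c(|x|\vee a)^{-d-\sigma}$. For $b<\infty$ and
$c>0$, Lemma~\ref{lem:compare} provides a unique solution
$U\in\mathcal B$ of $-\Lc_bU+cU^\alpha=g_a$. Define
\begin{equation}\label{eq:Lambda}
  \Lambda_{a,b}(c)=\mu_b\int U,\qquad
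  \Lambda=\liminf_{a\to0}\,\liminf_{b\to\infty}\Lambda_{a,b}(1)\in[0,\infty].
\end{equation}
Choose $L$ with $L^\sigma=c^{\gamma/(D-\gamma)}$. Then $L^dU(L\,\cdot)$
solves the same equation with parameters $(a/L,b/L,1)$. Since
$\mu_b=L^{-\sigma}\mu_{b/L}$, we get the dilation identity
\begin{equation}\label{eq:dilation}
  \Lambda_{a,b}(c)=c^{-\gamma/(D-\gamma)}\Lambda_{a/L,b/L}(1).
\end{equation}

Set $A_\pm=\Lambda c_\mp^{-\gamma/(D-\gamma)}$. For $v\ge1$, let
\[
  R_v=v^{1/(d-\sigma\gamma)},\qquad
  g_{a,v}(x)=\lambda_cv\,(|x|\vee aR_v)^{-d-\sigma}.
\]
Note that $v^\theta=vR_v^{-\sigma}=R_v^{d-\sigma(1+\gamma)}$ and
$|g_{a,v}|_1\le C_av^\theta$.

\begin{proposition}\label{prop:A}
As $v\to\infty$ and $r/R_v\to\infty$,
\[
  \limsup\,v^{-\theta}t_rH_r(v)\le A_+,\qquad
  \sup_{a>0}\,\liminf\,v^{-\theta}\cp_r(g_{a,v}\wedge vj_r)\ge A_- .
\]
\end{proposition}

\begin{proof}
With $N=R_v^\sigma$ we have $g_{a,v}=(g_a)_N$ and
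$v^\theta=N^{D-1-\gamma}$. Apply Proposition~\ref{prop:equation} along
subsequences, and compare $\Psi$ with $c_\pm z^\alpha$ by
Lemma~\ref{lem:compare}. For fixed $a$ and $b$, this gives
\begin{equation}\label{eq:A1}
  \Lambda_{a,b}(c_+)-o(1)\le v^{-\theta}\cp_{bR_v}(g_{a,v})
  \le\Lambda_{a,b}(c_-)+o(1).
\end{equation}

Next we raise the cutoff from $\rho=bR_v$ to $r$, using the second
formula in \eqref{eq:cap}. Let $Y\in[0,1]$ be a function of $K_\rho$.
Applying \eqref{eq:bias} to $Y$ and $1-Y$ gives
$|\E_r^*Y-\E_\rho^*Y|\le C\rho^{-\eps}$. Moreover,
$|\ell(s+s')-\ell(s)|\le1\wedge s'$. By Lemma~\ref{lem:return} and
\eqref{eq:UV},
\begin{equation}\label{eq:A2}
  v^{-\theta}\big|\cp_r(g_{a,v})-\cp_{bR_v}(g_{a,v})\big|
  \le C_a\,b^{\sigma-d/(1+\gamma)}+o(1).
\end{equation}
The exponent of $b$ is negative.

By \eqref{eq:Hcap}, subadditivity, Lemma~\ref{lem:screen} and
\eqref{eq:UV}, we have for small $a$
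\[
  H_r(v)/\chi_r\le\cp_r(g_{a,v})+Ca^\nu v^\theta+o(v^\theta).
\]
In the other direction, $g_{a,v}\wedge vj_r$ differs from $g_{a,v}$
only at the origin and beyond distance $r$. The difference has $\ell^1$
norm $o(v^\theta)$.

Combine these two observations with \eqref{eq:A1} and \eqref{eq:A2}.
Take the limit inferior as $b\to\infty$ and then as $a\to0$. Identity
\eqref{eq:dilation} gives both claims.
\end{proof}

\subsection{Step (B)}

Let $\varkappa=(\alpha+1)\Gamma(-\alpha)$. Since $q=(\alpha+1)\theta$,
a change of variables gives
\begin{equation}\label{eq:integral}
  \int_0^\infty\Upsilon_z(Av^\theta)\,qv^{-q-1}\,\diff v
  =\varkappa A^{\alpha+1}z^\alpha .
\end{equation}

\begin{proposition}\label{prop:B}
We have
$\varkappa A_-^{\alpha+1}\le c_-\le c_+\le\varkappa A_+^{\alpha+1}$.
\end{proposition}

\begin{proof}
Put $z=N^{-\gamma}$, $R=N^{1/\sigma}$ and $\rho=R/\log R$. By
Lemma~\ref{lem:read}, $\psi(z)\sim t_\rho\Phi_\rho(t_\rho z)$. The
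relevant weights are of order $v_N=N^{\gamma/\theta}$. They satisfy
\[
  v_N^{-q}=N^{-2\gamma-1},\qquad
  R_{v_N}^\sigma=N^{\gamma/(D-\gamma-1)}\le N^{1/2},
\]
because $D>3\gamma+1$. Proposition~\ref{prop:A} thus applies to them
with $r=\rho$.

\medskip\noindent\emph{Upper bound.}
Lemma~\ref{lem:upper} gives
$t_\rho\Phi_\rho(t_\rho z)\le\E[\Upsilon_z(t_\rho H_\rho(W))]$.
Lemma~\ref{lem:screen} gives $t_\rho H_\rho(v)\le t_\rho v+Cv^\theta$.
The weights with $t_\rho v>v^\theta$ contribute at most
$Czt_\rho^2\,\E W^2=o(z^\alpha)$. For the other weights, the integrand
is bounded by $\Upsilon_z(Cv^\theta)$. Rescale $v$ by $v_N$ and apply
the reverse Fatou lemma. Proposition~\ref{prop:A} and
\eqref{eq:integral} give $c_+\le\varkappa A_+^{\alpha+1}$.

\medskip\noindent\emph{Lower bound.}
Fix $0<A<A_-$ and $\eta\in(0,1)$. Choose $a$ for which the limit
inferior in Proposition~\ref{prop:A} exceeds $A$. Apply
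Lemma~\ref{lem:lower} with
\[
  j=j_\rho,\qquad w=\eta^2v_N,\qquad n=N^\gamma\rho^\sigma,\qquad
  g_v=(1-\eta)(g_{a,v}\wedge vj_\rho)\,\indic_{\eta v_N\le v\le v_N/\eta}.
\]
Then $g_v\le(v-w)j_\rho$, $|g_v|_1=O(N^\gamma)$ and
$G=O(N^{-\gamma-1})$. The last two terms of $\delta$ are
$O(\rho^\sigma/N)$. The first tends to $0$ by \eqref{eq:UV}, since
$n/\rho^{\sigma(1+\gamma)}\to\infty$. So $\delta\to0$. By the concavity
of $\cp_\rho$, we obtain for large $N$
\[
  t_\rho\Phi_\rho(t_\rho z)\ge
  \E\big[\Upsilon_z((1-\eta)AW^\theta);\ \eta v_N\le W\le v_N/\eta\big].
\]
Divide by $z^\alpha$. Let $N\to\infty$, then $\eta\to0$, then
$A\uparrow A_-$, and use \eqref{eq:integral}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:h}]
Since $0<c_-\le c_+<\infty$, Proposition~\ref{prop:B} forces
$0<\Lambda<\infty$. It also gives
\[
  \frac{c_+}{c_-}\le\Big(\frac{A_+}{A_-}\Big)^{\alpha+1}
  =\Big(\frac{c_+}{c_-}\Big)^{(2\gamma+1)/(D-\gamma)}.
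\]
The exponent is smaller than one, because $D>3\gamma+1$. Hence
$c_+=c_-\eqqcolon C_*$ and $A_+=A_-\eqqcolon A_*$, and these constants
satisfy the two stated relations.

Proposition~\ref{prop:A} gives $\limsup v^{-\theta}h(v)\le A_*$. The
matching lower bound follows from the same proposition and from
$H_r(v+\E W)\ge\chi_r\cp_r(vj_r)$, see \eqref{eq:Hcap}.
\end{proof}

\subsection{Step (C)}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In both regimes we now know that $\psi(z)\sim C_*z^\alpha$ for some
$C_*\in(0,\infty)$. Fix $f\in\mathcal B$ and put
$a_N(v)=N^\gamma\E_v[1-e^{-Z_N(f)}]$. Apply
Proposition~\ref{prop:equation} to $f/\bar h$, with $\iota=0$ and
$b=\infty$. By \eqref{eq:super}, the limit is $U_f$. In particular,
\begin{equation}\label{eq:C1}
  \E[Wa_N(W)]\to U_f(0).
\end{equation}

Fix $\rho\ge r_0$ and let $k=\lambda_cJ-j_\rho$. By
Lemma~\ref{lem:branch}(ii),
\[
  a_N(v)\le N^\gamma\,\E_v\ang{K_\rho,\ f_N/\bar h+k*u_\infty}.
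\]
By dominated convergence, the right-hand side tends to
$t_\rho H_\rho(v)U_f(0)$. Letting $\rho\to\infty$ gives
$\limsup a_N(v)\le h(v)U_f(0)$. Taking $\rho=r_0$ gives
$a_N(v)\le C_fv$.

Since $\E[Wh(W)]=1$, these two bounds and \eqref{eq:C1} imply
\[
  \E\big[W\,|a_N(W)-h(W)U_f(0)|\big]\to0 .
\]
As for $H_j$, the function $a_N(v)$ increases and $a_N(v)/v$ decreases.
The functions $a_N$ are therefore equicontinuous, and
$a_N(v)\to h(v)U_f(0)$ for every $v\ge1$.

Now consider the finite measures
$N^\gamma(1-e^{-Z(1)})\,\P_v(Z_N\in\diff Z)$. Apply the last limit to
$f+1$ and to $f$, and subtract. This shows that their Laplace
functionals converge on $\mathcal B$ to that of
$h(v)(1-e^{-Z(1)})\,\NN_0(\diff Z)$. Compactly supported $f$ give
convergence for the vague topology, and constant $f$ give convergence
of the total mass. Together they give convergence for the weak topology
\cite[Chapter~4]{Kal}.

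By \eqref{eq:Nmass}, the bounded function
$\indic_{Z(1)\ge1}/(1-e^{-Z(1)})$ is continuous $\NN_0$-almost
everywhere. Hence, for every bounded continuous $F$,
\[
  N^\gamma\,\E_v[F(Z_N);Z_N(1)\ge1]\to h(v)\,\NN_0[F(Z);Z(1)\ge1].
\]
Taking $F=1$ and $n=\bar hN^{1+\gamma}$ gives (1), and taking ratios
gives (2). The same argument applies under $\P$, since
$\E[a_N(W)]\to\bar h\,U_f(0)$.
\end{proof}

\section{Appendix}

We collect two technical results. The first is the argument of Aizenman
and Barsky \cite{AB}, written for vertex-disjoint paths.

\begin{lemma}\label{lem:AB}
Suppose that $1\le W\le w$ and that
$M_{\lambda_1J}(s)\ge cs^{1/(p-1)}$ for $s\le1$, where $p>2$. Then
there is an infinite cluster at every $\lambda_2>\lambda_1$.
\end{lemma}

\begin{proof}
Let $\lambda\in[\lambda_1,\lambda_2]$. Join each $x$ to an extra vertex
$\mathfrak g$ by a Poisson number of edges with mean $sW_x$. Clusters
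are still taken in $\Z^d$. Then $M=\E[W_0;0\conn\mathfrak g]$. By
concavity in $v$, we have $\P_v(0\conn\mathfrak g)\le wM$ for $v\le w$.
Put
\[
  I=\sum_{x,y}J(x-y)\,\E[W_0W_xW_y;\ x\in K,\ 0\not\conn\mathfrak g,\
  y\conn\mathfrak g].
\]
The compensation formula gives
$\int_{\lambda_1}^{\lambda_2}I\,\diff\lambda\le M_{\lambda_2J}(s)$. We
claim that
\begin{equation}\label{eq:AB}
  M\le s\,\partial_sM+CM^2+CMI .
\end{equation}

The event that $K$ has exactly one edge to $\mathfrak g$ contributes
$s\,\partial_sM$. If there are at least two such edges, let $y\in\Z^d$
be the last vertex that lies on every path from $0$ to $\mathfrak g$.
There are then two paths from $y$ to $\mathfrak g$ with no common edge
or inner vertex. This is clear if $y$ is adjacent to $\mathfrak g$, and
follows from Menger's theorem otherwise. By the BK inequality, the case
$y=0$ contributes at most $CM^2$.

For $y\ne0$, let $A$ be the cluster of $0$ after deleting $y$. It has
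no edge to $\mathfrak g$, so it is finite. It is adjacent to $y$, and
both paths avoid it. Condition on $A$ and $W_y$. Let $\pi\le wM$ be the
probability that $y\conn\mathfrak g$ outside $A$, and let
$a=\lambda W_y\ang{A,J(y-\cdot)}\le C$. By the BK inequality, our event
has conditional probability at most
\[
  a\pi^2\le CM\,a\,e^{-a}\pi .
\]
Here $e^{-a}\pi$ is the conditional probability that $K=A$ and
$y\conn\mathfrak g$. Summing over $y$ gives $CMI$, which proves
\eqref{eq:AB}.

Divide \eqref{eq:AB} by $sM$, and integrate over
$\lambda\in[\lambda_1,\lambda_2]$ and $s\in[s_0,s_1]$. This gives
\[
  (\lambda_2-\lambda_1)\log\frac{s_1}{s_0}
  \le(\lambda_2-\lambda_1)\log\frac w{M_{\lambda_1J}(s_0)}
  +CM_{\lambda_2J}(s_1)\log\frac{s_1}{s_0}.
\]
Letting $s_0\to0$, we find
$CM_{\lambda_2J}(s_1)\ge(\lambda_2-\lambda_1)(p-2)/(p-1)$. Finally,
letting $s_1\to0$ shows that $\E[W_0;|K|=\infty]>0$.
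\end{proof}

\begin{lemma}\label{lem:compare}
Let $b\in(0,\infty]$ and $f\in\mathcal B$. Let $\Psi_1\ge\Psi_2$ be
continuous and strictly increasing. If $U_1,U_2\in\mathcal B$ solve
$-\Lc_bU_i+\Psi_i(U_i)=f$ in the sense of distributions, then
$U_1\le U_2$. For $b<\infty$ and $\Psi(z)=cz^\alpha$, a solution in
$\mathcal B$ exists.
\end{lemma}

\begin{proof}
Suppose that $V=U_1-U_2$ has supremum $S>0$. We have
$\Lc_bV\ge\Psi_2(U_1)-\Psi_2(U_2)$, which is at least some $c'>0$ on
$\{V\ge S/2\}$. Let $\tilde V$ be a fine mollification of $V$. By
uniform continuity, $\sup\tilde V>3S/4$, and $\Lc_b\tilde V\ge c'$ on
$\{\tilde V\ge3S/4\}$.

All derivatives of $\tilde V$ are bounded. Some sequence of its
translates therefore converges locally, with all derivatives, to a
function with a positive global maximum at $0$. At that point $\Lc_b$
of the limit is non-positive, and it is also at least $c'$. This is a
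contradiction.

For existence, let $z_0=\Psi^{-1}(|f|_\infty)$ and $\xi>\Psi'(z_0)$.
The map $U\mapsto(\xi-\Lc_b)^{-1}(f+\xi U-\Psi(U))$ preserves the set
$\{U\in\mathcal B:U\le z_0\}$. It contracts the supremum norm by the
factor $\xi/(\xi+\mu_b)<1$, and its fixed point is a solution.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman and D.~J. Barsky. Sharpness of the phase
transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.
\bibitem{AN} M.~Aizenman and C.~M. Newman. Tree graph inequalities and
critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{AGH} R.~Arratia, S.~Garibaldi and A.~W. Hales. The van den
Berg--Kesten--Reimer operator and inequality for infinite spaces.
\emph{Bernoulli} 24, 2018.
\bibitem{BHL} S.~Bhamidi, R.~van der Hofstad and J.~S.~H. van
Leeuwaarden. Novel scaling limits for critical inhomogeneous random
graphs. \emph{Ann. Probab.} 40, 2012.
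\bibitem{CD} A.~Caicedo and M.~Dickson. Critical exponents for marked
random connection models. arXiv:2305.07398.
\bibitem{CK} A.~Caicedo and L.~Kolesnikov. Sharpness of the percolation
phase transition for weighted random connection models.
arXiv:2512.21742.
\bibitem{Cir} L.~Cirigliano. How universal is the mean-field
universality class for percolation in complex networks?
arXiv:2506.17175.
\bibitem{CbAH} R.~Cohen, D.~ben-Avraham and S.~Havlin. Percolation
critical exponents in scale-free networks. \emph{Phys. Rev. E} 66, 2002.
\bibitem{CG} G.~Conchon-Kerjan and C.~Goldschmidt. The stable graph:
the metric space scaling limit of a critical random graph with i.i.d.\
power-law degrees. \emph{Ann. Probab.} 51, 2023.
\bibitem{DHH} M.~Deijfen, R.~van der Hofstad and G.~Hooghiemstra.
Scale-free percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.}
49, 817--838, 2013.
\bibitem{DHW} P.~Deprez, R.~S. Hazra and M.~V. W\"uthrich.
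Inhomogeneous long-range percolation for real-life network modeling.
\emph{Risks} 3, 2015.
\bibitem{DH} M.~Dickson and M.~Heydenreich. The triangle condition for
the marked random connection model. arXiv:2210.07727.
\bibitem{FST} F.~Foutel-Rodier, E.~Schertzer and J.~Tourniaire.
Convergence of spatial branching processes to $\alpha$-stable CSBPs:
Genealogy of semipushed fronts. arXiv:2402.05096.
\bibitem{HS} T.~Hara and G.~Slade. The scaling limit of the incipient
infinite cluster in high-dimensional percolation. II. Integrated
super-Brownian excursion. \emph{J. Math. Phys.} 41, 2000.
\bibitem{Hut} T.~Hutchcroft. Critical long-range percolation I: High
effective dimension. arXiv:2508.18807.
\bibitem{Iscoe} I.~Iscoe. A weighted occupation time for a class of
measure-valued branching processes. \emph{Probab. Theory Related
Fields} 71, 1986.
\bibitem{Janson} S.~Janson. Poisson approximation for large deviations.
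\emph{Random Structures Algorithms} 1, 1990.
\bibitem{Kal} O.~Kallenberg. \emph{Random Measures, Theory and
Applications}. Springer, 2017.
\bibitem{Wu} Z.~Wu, C.~Lagorio, L.~A. Braunstein, R.~Cohen, S.~Havlin
and H.~E. Stanley. Numerical evaluation of the upper critical dimension
of percolation in scale-free networks. arXiv:0705.1547.
\end{thebibliography}

\end{document}
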